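\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\Ric}{Ric}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem*{theo*}{Theorem}
\newtheorem*{fact}{Fact}
\newtheorem*{rema}{Remark}

\title{On the hoop conjecture for apparent horizons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Thorne's hoop conjecture predicts that a black hole of mass $m$ must fit inside a region whose circumference in every direction is at most about $4\pi m$. We prove this necessity half of the conjecture, with no symmetry or smallness assumption. In time symmetric initial data, a connected apparent horizon is always enclosed by a stable sphere of constant mean curvature $2/(3\sqrt3\,m)$, and this value is optimal. The circumference of that sphere, measured as twice its intrinsic diameter, is at most $\sqrt3\cdot4\pi m$. For general initial data that obey the dominant energy condition and contain no non-separating spheres, every connected weakly outer trapped boundary is enclosed by a sphere whose circumference is at most a universal multiple of the ADM energy.
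\end{abstract}

\maketitle

\section*{Statement of results}

Thorne's hoop conjecture \cite{Tho72} proposes that a mass $m$ is hidden behind a horizon when, and only when, it has been compressed into a region whose circumference in every direction is at most about $4\pi m$. The words ``only when'' predict that a very elongated body is not a black hole, however dense it may be. This is the half of the conjecture that we prove.

Gibbons \cite{Gib09} suggested measuring the circumference on the apparent horizon itself, through its Birkhoff invariant. Mantoulidis and Schoen \cite{MS15} disproved the resulting inequality. They showed that any metric on the two sphere with $\lambda_1(-\Delta+K)>0$ occurs as an apparent horizon, with ADM mass as close to $(\area/16\pi)^{1/2}$ as one likes. Applied to a long convex surface, their theorem also shows that the diameter of a horizon is not bounded by any multiple of the mass. Thorne's conjecture, however, concerns a \emph{region} that contains the black hole, and the long horizons of \cite{MS15} lie behind round spheres of circumference close to $4\pi m$. We show that a small enclosing sphere is always present.

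For a two sphere $\Sigma$ with a Riemannian metric we define the \emph{circumference} to be
\[ \cC(\Sigma)=2\diam(\Sigma), \]
where the diameter is intrinsic. Thus any two points of $\Sigma$ lie on a closed curve in $\Sigma$ of length at most $\cC(\Sigma)$. For a prolate spheroid this is the polar circumference.

Our three-manifolds are connected, orientable and complete, with nonempty compact boundary and one asymptotically flat end. On the end we assume, as in \cite{SY81}, that $g-\delta=O(r^{-1})$ and $R_g=O(r^{-4})$, and that the second fundamental form of the slice satisfies $k=O(r^{-2})$ and $\tr k=O(r^{-3})$, with the corresponding decay of derivatives. A surface \emph{encloses} a set if it separates that set from infinity. An \emph{exterior region} is such a manifold with $R_g\ge0$ whose boundary is minimal and which contains no other closed minimal surface. It is the part of a time symmetric initial data set outside the apparent horizon. The following is proved in Sections \ref{sec:diam} and \ref{sec:cmc}.

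\begin{theo*}
Let $(M^3,g)$ be an exterior region of ADM mass $m$, and let $S$ be a component of $\partial M$. Put $H=2/(3\sqrt3\,m)$ if $\partial M$ is connected and $H=3/(8m)$ otherwise. Then $S$ is enclosed by a smooth embedded sphere $\Sigma$ such that
\begin{enumerate}[(i)]
\item $\Sigma$ has constant mean curvature $H$ and is stable,
\item $\area(\Sigma)\le36\pi m^2$, and
\item $\cC(\Sigma)\le\sqrt3\cdot4\pi m$ if $\partial M$ is connected, and $\cC(\Sigma)\le\frac{16}9\cdot4\pi m$ otherwise.
\end{enumerate}
\end{theo*}

Stability is meant with respect to all variations, with no volume constraint. In Sections \ref{sec:conf} and \ref{sec:hoop} we remove the assumption of time symmetry. Recall that the dominant energy condition is $\mu\ge|J|$, where $2\mu=R_g+(\tr k)^2-|k|^2$ and $J=\divg(k-(\tr k)g)$. The boundary is \emph{weakly outer trapped} if $\theta_+=H_{\partial M}+\tr_{\partial M}k\le0$ for the normal pointing into $M$.

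\begin{theo*}
There is a universal constant $C$ with the following property. Let $(M^3,g,k)$ have ADM energy $E$, obey the dominant energy condition, and have weakly outer trapped boundary. Suppose that every embedded sphere in $M$ separates. Then each component of $\partial M$ is enclosed by a smooth embedded sphere $\Sigma$ with
\[ \cC(\Sigma)\le CE\qquad\text{and}\qquad\area(\Sigma)\le CE^2. \]
\end{theo*}

The topological hypothesis holds for every domain in $\RR^3$. Its purpose is to exclude a wormhole with two distant mouths. We add four comments.

\begin{enumerate}[(a)]
\item The conclusion can be phrased with actual hoops. By \cite{LNR15}, a sphere of diameter $d$ and area $A$ is swept out by loops of length at most $200\,d\max\{1,\log(\sqrt A/d)\}$ based at any prescribed point. So a hoop whose length is a universal multiple of $E$ can be pinned at an arbitrary point of $\Sigma$ and passed over the black hole.
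\item There are no spindle black holes. Suppose that $M\subset\RR^3$ and $g\ge\delta$, as for Brill--Lindquist data or for conformally flat metrics on $\RR^3$ with $R_g\ge0$. A horizon component lies in the convex hull of its enclosing sphere, so its Euclidean diameter is at most $CE$. In time symmetry it is at most $32\pi m/9$. This explains the absence of horizons around long spheroids that was found numerically in \cite{NST88}.
\item The value $2/(3\sqrt3\,m)$ cannot be increased. In the Schwarzschild metric, the mean curvature of a surface enclosing the horizon, at a point where the area radius $r$ is least, is at most $2r^{-1}(1-2m/r)^{1/2}\le2/(3\sqrt3\,m)$. Equality holds on the photon sphere $r=3m$.
\item We do not determine the best constant in (iii). In the Schwarzschild metric every enclosing sphere has $\cC\ge4\pi m$, so for connected horizons the best factor lies between $1$ and $\sqrt3$. We also make no claim about the sufficiency half of Thorne's conjecture, whose formulation requires a choice of quasi-local mass.
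\end{enumerate}

The earlier rigorous results on the necessity half that we know of concern spherical symmetry or special families of data; see \cite{BMO88}, \cite{BIL91}, \cite{Fla91} and the discussion in \cite{Sen08}. The theorem of Schoen and Yau \cite{SY83} goes in the opposite direction, producing a horizon from a lower bound on the density. The Riemannian Penrose inequality \cite{HI01}, \cite{Bra01} and its spacetime versions \cite{ABKK25}, \cite{OAI26} bound the area of an enclosing surface, and this places no restriction on its length. To our knowledge, the theorems above are the first general bounds on the circumference in every direction.

It is known that a stable sphere of constant mean curvature $H>0$ has diameter at most $4\pi/3H$, by the method of \cite{SY83}. Our task is to find one with $H$ of order $1/m$. We inflate the horizon while keeping its mean curvature between $0$ and $H$. If it grew indefinitely, its Hawking mass would at some point exceed $m$, contrary to \cite{HI01}. So it must come to rest. The functional we use is a case of Gromov's $\mu$-bubble functional \cite{Gro96}. Stability and the Hawking mass have been combined for other purposes in \cite{CY88} and \cite{Zhu24}, and area bounds modelled on the photon sphere appear in \cite{STIY17}.

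Without time symmetry, Jang's equation leads to a metric of non-negative scalar curvature. The conformal factor involved has no a priori lower bound, so lengths may be lost. We recover them by creating an artificial horizon of larger mass, and by showing that the stability inequality controls the conformal factor on the sphere that encloses it.

Throughout, $C$ and $c$ denote positive universal constants that may change from line to line.

\section{Diameter estimates for the operator $-\Delta+K$}
\label{sec:diam}

In this section $(\Sigma,\gamma)$ is a closed connected orientable surface with Gauss curvature $K$. We assume that, for a smooth function $V$ and a constant $\lambda$ with $V\ge\lambda>0$,
\begin{equation}
\label{eq:spec}
\int_\Sigma V\phi^2\,dA\le\int_\Sigma|\nabla\phi|^2+K\phi^2\,dA\qquad\text{for all }\phi.
\end{equation}
Taking $\phi=1$ shows that $\Sigma$ is a sphere. The first two lemmas are known, and we recall their short proofs. The first is due to Schoen and Yau \cite{SY83}.

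\begin{lemm}[Diameter lemma]
\label{lem:diam}
Any two distinct points of $\Sigma$ are joined by a unit speed curve, defined on an interval $[0,l]$, along which
\[ \int_0^lV\eta^2\,ds\le\frac43\int_0^l(\eta')^2\,ds\qquad\text{for all }\eta\in H^1_0(0,l). \]
Its length satisfies $l\le2\pi/\sqrt{3\lambda}$.
\end{lemm}
\begin{proof}
Let $\varphi>0$ be a first eigenfunction of $-\Delta+K-V$. The metric $\varphi^2\gamma$ has Gauss curvature
\[ \varphi^{-2}(K-\Delta\log\varphi)\ge\varphi^{-2}(V+|\nabla\log\varphi|^2). \]
Join the two points by a minimizing geodesic of $\varphi^2\gamma$, parametrize it by $\gamma$-arclength, and put $b=(\log\varphi)'$. The second variation of length gives
\[ \int_0^l\varphi^{-1}(V+b^2)\zeta^2\,ds\le\int_0^l\varphi^{-1}(\zeta')^2\,ds \]
for $\zeta$ vanishing at the endpoints. Take $\zeta=\varphi^{1/2}\eta$ and use
\[ (\eta'+\tfrac12b\eta)^2-b^2\eta^2\le\tfrac43(\eta')^2. \]
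This proves the inequality. The choice $\eta=\sin(\pi s/l)$ bounds $l$.
\end{proof}

The second is Pogorelov's area estimate, in the form found in \cite{Cas06}.

\begin{lemm}
\label{lem:area}
If a Riemannian two sphere of diameter $D$ satisfies $\int\frac53|\nabla\phi|^2+K\phi^2\ge0$ for all $\phi$, then its area $A$ is at most $12\pi D^2$.
\end{lemm}
\begin{proof}
Let $r$ be the distance from a point, $B_r$ the corresponding ball, and $L(r)$ the length of its boundary. The Fiala--Hartman inequality \cite[Chapter 4]{SST03} states that $L'\le2\pi\chi(B_r)-\int_{B_r}K$ in the sense of distributions. Here $\chi(B_r)\le2$. For $\phi=1-r/D$ we obtain
\[ \int K\phi^2=\int_0^D\frac2D\Big(1-\frac rD\Big)\Big(\int_{B_r}K\Big)\,dr\le4\pi-\frac{2A}{D^2}. \]
Since $\int|\nabla\phi|^2=A/D^2$, the result follows.
\end{proof}

The next lemma will be needed only in Section \ref{sec:conf}. It bounds the diameter of one conformal metric from above, given a lower bound for the area of the reciprocal one.

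\begin{lemm}[Reciprocity lemma]
\label{lem:recip}
Suppose that $V\ge\lambda+\frac32|\nabla f|^2$ for a smooth function $f$ on $\Sigma$. Let $D_\pm$ and $A_\pm$ be the diameter and area of $\gamma_\pm=e^{\pm2f}\gamma$. Then
\[ A_\pm\le12\pi D_\pm^2\qquad\text{and}\qquad D_+D_-\le C/\lambda. \]
\end{lemm}
\begin{proof}
The curvature form of $\gamma_\pm$ is $(K\mp\Delta f)\,dA$, and
\[ \Big|\int\phi^2\Delta f\,dA\Big|\le\int\tfrac32|\nabla f|^2\phi^2+\tfrac23|\nabla\phi|^2\,dA. \]
The Dirichlet integral is conformally invariant, so \eqref{eq:spec} shows that Lemma \ref{lem:area} applies to $\gamma_\pm$. This is the first claim.

Write $d_\pm$ for the distance of $\gamma_\pm$. We claim that some pair $x,y$ has both $d_+(x,y)\ge D_+/2$ and $d_-(x,y)\ge D_-/3$. Suppose not, and take $p,q$ with $d_+(p,q)=D_+$. Then $d_-(p,q)<D_-/3$. Every point is at $d_+$-distance at least $D_+/2$ from one of $p,q$, and hence at $d_-$-distance less than $D_-/3$ from that one. All $d_-$-distances are then less than $D_-$, which is absurd.

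Join $x$ to $y$ by the curve of Lemma \ref{lem:diam}. Along it $\int(f')^2\eta^2\le\int(\eta')^2$. Fix $t\in(0,l/2)$ and put $\Lambda=\log(l/2t)$. Let $\eta=\sqrt s$ on $[t,l/2]$, and extend $\eta$ linearly to zero on the two remaining intervals. We get
\[ \int_t^{l/2}s\,(f')^2\,ds\le2+\Lambda/4. \]
By the Cauchy--Schwarz inequality,
\[ |f(t)-f(l/2)|\le\sqrt{\Lambda(2+\Lambda/4)}\le2+\Lambda/2. \]
Thus $e^{|f(t)-f(l/2)|}\le e^2(l/2t)^{1/2}$, whose integral over $(0,l/2)$ is $e^2l$. The other half of the curve is treated in the same way. Therefore
\[ \frac{D_+D_-}6\le\int_0^le^f\,ds\int_0^le^{-f}\,ds\le4e^4l^2\le\frac C\lambda.\qedhere \]
\end{proof}

\section{Enclosing horizons by stable spheres}
\label{sec:cmc}

A closed surface of constant mean curvature, with unit normal $\nu$ and second fundamental form $\mathrm{II}$, is \emph{stable} if
\[ \int_\Sigma(\Ric(\nu,\nu)+|\mathrm{II}|^2)\phi^2\le\int_\Sigma|\nabla\phi|^2\qquad\text{for all }\phi. \]
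By the Gauss equation and $|\mathrm{II}|^2\ge H^2/2$, such a surface satisfies \eqref{eq:spec} with
\begin{equation}
\label{eq:V}
V=\tfrac34H^2+\tfrac12R_g.
\end{equation}
A bounded set, or its boundary, is \emph{outer minimizing} if no bounded set containing it has smaller perimeter. We now prove the first theorem, with one additional conclusion for later use.

\begin{theo}
\label{thm:cmc}
Let $(M^3,g)$ be an exterior region of mass $m$, and let $S$ be a component of $\partial M$. Put $H=2/(3\sqrt3\,m)$ if $\partial M$ is connected and $H=3/(8m)$ otherwise. Then $S$ is enclosed by a smooth embedded sphere $\Sigma$ in the interior of $M$ such that
\begin{enumerate}[(i)]
\item $\Sigma$ has constant mean curvature $H$ and is stable,
\item $\area(\Sigma)\le36\pi m^2$,
\item $\cC(\Sigma)\le8\pi/3H$, and
\item the union of $\Sigma$ with the components of $\partial M$ that it does not enclose is outer minimizing.
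\end{enumerate}
\end{theo}

We will use two facts about exterior regions.

\begin{fact}
An exterior region is diffeomorphic to $\RR^3\setminus W$, where $W$ is a union of open balls $W_1,\dots,W_n$ with disjoint closures, and its boundary is outer minimizing. Any asymptotically flat manifold with $R_g\ge0$, whose boundary has non-positive mean curvature for the normal pointing into the manifold, contains an exterior region with the same end \cite[Section 4]{HI01}. An exterior region satisfies $\area(\partial M)\le16\pi m^2$ \cite{Bra01}.
\end{fact}

We number the balls so that $S=\partial W_1$, and we extend $g$ over $W$ in any smooth way.

\begin{fact}
Let $\Omega\subset\RR^3$ be a bounded outer minimizing open set whose boundary $\Sigma$ is connected and of class $C^1\cap W^{2,2}$. Suppose that each $W_j$ is either contained in $\Omega$ or at positive distance from it. Then
\begin{equation}
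\label{eq:hawking}
\sqrt{\frac{\area(\Sigma)}{16\pi}}\Big(1-\frac1{16\pi}\int_\Sigma H_\Sigma^2\Big)\le m.
\end{equation}
This is the monotonicity of the Hawking mass along the weak inverse mean curvature flow from $\Omega$, with jumps over the remaining balls \cite[Sections 5--7]{HI01}.
\end{fact}

All sets below are bounded and of finite perimeter. We write $P$ for perimeter, $|\cdot|$ for volume, and
\[ \cA(\Omega)=P(\Omega)-H|\Omega|, \]
where for the moment $H$ is any positive number. We will often use the inequality $P(F\cup\Omega)+P(F\cap\Omega)\le P(F)+P(\Omega)$, which also holds for $\cA$. Call a set $\Omega\supset W$ \emph{admissible} if
\begin{enumerate}[(I)]
\item $P(\Omega)\le P(F)$ whenever $F\supset\Omega$, and
\item $\cA(\Omega)\le\cA(F)$ whenever $W\subset F\subset\Omega$.
\end{enumerate}
The set $W$ itself is admissible.

\begin{lemm}
\label{lem:reg}
The boundary of an admissible set is an embedded surface of class $C^{1,\alpha}\cap W^{2,2}$, with mean curvature in $[0,H]$ almost everywhere. Its area in the unit ball about any of its points has a positive lower bound, depending only on $g$ and an upper bound for $H$. A sequence of admissible sets in a fixed bounded region has a subsequence whose boundaries converge in $C^1$ to the boundary of an admissible set.
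\end{lemm}
\begin{proof}
Let $\Omega$ be admissible and $F$ arbitrary. By (I), $P(F\cap\Omega)\le P(F)$. Extend the unit normal of $\partial W$ to a smooth compactly supported vector field of length at most one, and apply the divergence theorem on $W\setminus F$. This gives
\[ P((F\cap\Omega)\cup W)\le P(F\cap\Omega)+\Lambda_0|W\setminus F|, \]
with $\Lambda_0$ depending only on $g$. Applying (II) to $(F\cap\Omega)\cup W$, we conclude that
\[ P(\Omega)\le P(F)+(\Lambda_0+H)\,|F\triangle\Omega|. \]
So $\Omega$ is an almost minimizer of perimeter with a uniform constant. In dimension three such sets have $C^{1,\alpha}$ boundary with bounded mean curvature, and they obey the density bound and the $C^1$ compactness stated above \cite[Part III]{Mag12}. Bounded mean curvature gives $W^{2,2}$ regularity.

The mean curvature is non-negative by (I). It is at most $H$ away from $\partial W$ by (II), and it vanishes almost everywhere on $\partial\Omega\cap\partial W$ because $\partial W$ is minimal.

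Finally, let admissible sets $\Omega^j$ converge to $\Omega$. If $F\supset\Omega$, then (I) gives $P(F\cap\Omega^j)\le P(F)$. If $W\subset F\subset\Omega$, then (II) gives $\cA(F\cup\Omega^j)\le\cA(F)$. By lower semicontinuity of the perimeter, $\Omega$ is admissible.
\end{proof}

We take admissible sets to be open, and we write $\Omega_1$ for the component of $\Omega$ that contains $W_1$. Call an admissible set \emph{simple} if each of its other components is one of the balls $W_j$.

\begin{lemm}[Gap lemma]
\label{lem:gap}
If $\Omega$ is simple, then $\partial\Omega_1$ is connected. If its area is $4\pi r^2$, then
\[ h(r):=\frac r2\Big(1-\frac{H^2r^2}4\Big)\le m. \]
\end{lemm}
\begin{proof}
Let $W'=\Omega\setminus\Omega_1$. For $F\supset\Omega_1$ we have
\[ P(\Omega_1)+P(W')=P(\Omega)\le P(F\cup W')\le P(F)+P(W'), \]
so $\Omega_1$ is outer minimizing. In particular its complement has no bounded component. Since $\Omega_1$ and its complement in $\RR^3$ are both connected, so is $\partial\Omega_1$. The inequality follows from \eqref{eq:hawking} and Lemma \ref{lem:reg}.
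\end{proof}

\begin{lemm}[Inflation lemma]
\label{lem:inflate}
If $\Omega$ is simple, then at least one of the following holds:
\begin{enumerate}[(i)]
\item for every $\delta>0$ there is a simple set $\Omega'$ with $|\Omega'|>|\Omega|$ and $P(\Omega')\le P(\Omega)+\delta$;
\item $\partial\Omega_1$ is a smooth stable surface of constant mean curvature $H$ in the interior of $M$.
\end{enumerate}
\end{lemm}
\begin{proof}
For $0<\varepsilon<1$ let $U_\varepsilon$ be the union of $W$ and the $\varepsilon$-neighborhood of $\Omega_1$, and put
\[ \cA_\varepsilon(F)=P(F)-H|F\cap U_\varepsilon|. \]
Large coordinate spheres are mean convex, so intersecting with a large coordinate ball does not increase the perimeter. Hence $\cA_\varepsilon$ has a minimizer $F_\varepsilon$ among all sets containing $\Omega$, and we may take it inside a ball that does not depend on $\varepsilon$.

In fact $F_\varepsilon$ minimizes $\cA_\varepsilon$ among all $F\supset W$. Indeed $\cA_\varepsilon=\cA$ on subsets of $\Omega$, so (II) gives
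\[ \cA_\varepsilon(F)\ge\cA_\varepsilon(F\cup\Omega)+\cA(F\cap\Omega)-\cA(\Omega)\ge\cA_\varepsilon(F_\varepsilon). \]
For $F\supset F_\varepsilon$ this implies $P(F_\varepsilon)\le P(F)$. For $W\subset F\subset F_\varepsilon$ it implies $P(F_\varepsilon)\le P(F)+H|F_\varepsilon\setminus F|$. Thus $F_\varepsilon$ is admissible. Comparison with $\Omega$ gives
\begin{equation}
\label{eq:small}
P(F_\varepsilon)\le P(\Omega)+H|U_\varepsilon\setminus\Omega|.
\end{equation}

By Lemma \ref{lem:reg} the surfaces $\partial F_\varepsilon$ converge in $C^1$ to an embedded surface along some sequence $\varepsilon\to0$, to which we now restrict. Distinct components of $F_\varepsilon$ then stay a definite distance apart. For small $\varepsilon$, a component that does not contain $\Omega_1$ is therefore at positive distance from $U_\varepsilon\setminus W$. Its boundary is stationary for area away from $\partial W$, so its mean curvature vanishes almost everywhere. That boundary is a smooth closed minimal surface in $M$, and hence the component is one of the $W_j$. So $F_\varepsilon$ is simple.

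If $|F_\varepsilon|>|\Omega|$ for all small $\varepsilon$ in the sequence, then (i) follows from \eqref{eq:small}. Otherwise $\Omega$ minimizes some $\cA_\varepsilon$ among all sets containing $W$, and $\cA_\varepsilon=\cA$ for small deformations of $\partial\Omega_1$. Outward variations show that the mean curvature of $\partial\Omega_1$ is at least $H$ almost everywhere. By Lemma \ref{lem:reg} it equals $H$, so $\partial\Omega_1$ is smooth. It cannot touch a minimal surface that it encloses, since its mean curvature would be non-positive at the point of contact. Variations in both directions are therefore allowed, and the second variation of $\cA$ gives stability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cmc}]
Let $B=\area(\partial M)-\area(S)$. Suppose first that $H<2/(3\sqrt3\,m)$. Then $h(3m)>m$, so the concave function $h$ exceeds $m$ exactly on an interval $(r_-,r_+)$ with $2m<r_-<3m<r_+$. Suppose also that
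\begin{equation}
\label{eq:wide}
4\pi r_-^2+B<4\pi r_+^2,
\end{equation}
and fix a number $A_0$ strictly between the two sides.

Consider the family of simple sets with $P(\Omega)\le A_0$. It contains $W$, because $\area(S)\le16\pi m^2<4\pi r_-^2$. Every member has $\area(\partial\Omega_1)<4\pi r_+^2$, and the gap lemma improves this to
\begin{equation}
\label{eq:improve}
\area(\partial\Omega_1)\le4\pi r_-^2,\qquad P(\Omega)\le4\pi r_-^2+B<A_0.
\end{equation}
The surfaces $\partial\Omega_1$ are connected and have bounded area, so the density bound of Lemma \ref{lem:reg} bounds their extrinsic diameter. Since they enclose $W_1$, they lie in a fixed bounded region. By the same lemma the family is compact, as $C^1$ limits of simple sets are simple. Choose a member of largest volume. By \eqref{eq:improve} it cannot satisfy alternative (i) of the inflation lemma. Hence $\Sigma=\partial\Omega_1$ has properties (i), (ii) and (iv) of the theorem.

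Now let $H=3/(8m)$. Then $r_-=\frac83m$ and $r_+=\frac43(\sqrt{13}-1)m$, so
\[ r_+^2-r_-^2=\tfrac{32}9(5-\sqrt{13})\,m^2>4m^2. \]
Since $B\le16\pi m^2$, condition \eqref{eq:wide} holds.

If $\partial M$ is connected, then $B=0$ and \eqref{eq:wide} holds for every $H<2/(3\sqrt3\,m)$. Let $H$ increase to this value. The estimates above are uniform, so a subsequence of the surfaces converges in $C^1$, and then smoothly by elliptic regularity. The limit is stable and outer minimizing, and it has area at most $36\pi m^2$. As before, it cannot touch $\partial M$.

In either case \eqref{eq:V} lets us take $\lambda=\frac34H^2$ in Section \ref{sec:diam}. So $\Sigma$ is a sphere of diameter at most $4\pi/3H$, which is (iii).
\end{proof}

\section{Enclosing spheres in conformally related metrics}
\label{sec:conf}

To leave time symmetry we must measure the enclosing sphere in a metric $e^{2f}g$. We will have no upper bound for $f$, and will only know that its gradient is dominated by the scalar curvature. This turns out to be enough.

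\begin{theo}
\label{thm:conf}
Let $(M^3,g)$ be an exterior region of mass $m$, and let $f$ be a smooth function on $M$ that tends to zero at infinity and satisfies $R_g\ge3|\nabla f|^2$. Then each component $S$ of $\partial M$ is enclosed by a smooth embedded sphere $\Sigma$ with
\[ \diam(\Sigma,e^{2f}g)\le Cm\qquad\text{and}\qquad\area(\Sigma,e^{2f}g)\le Cm^2. \]
\end{theo}

\begin{rema}
The sphere of Theorem \ref{thm:cmc} may lie entirely in a region where $f$ is large. We will push it out of that region by first adding mass to $S$.
\end{rema}

We begin by showing that the set $\{f\ge1\}$ has capacity at most $Cm$.

\begin{lemm}[Capacity lemma]
\label{lem:cap}
There is a locally Lipschitz function $\xi:M\to[0,1]$ that equals $1$ on $\{f\ge1\}$, tends to zero at infinity, and satisfies $\int_M|\nabla\xi|^2\le16\pi m$.
\end{lemm}
\begin{proof}
Solve $-8\Delta u+R_gu=0$ with Neumann condition on $\partial M$ and $u\to1$ at infinity. Then $0<u\le1$, and $u^4g$ is scalar flat with minimal boundary. Its mass is
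\[ m-\frac1{16\pi}\int_M8|\nabla u|^2+R_gu^2, \]
and this is non-negative by the first Fact of Section \ref{sec:cmc}. Put $\xi=1-u\min\{1,(1-f)_+\}$. Then
\[ |\nabla\xi|^2\le2|\nabla u|^2+2u^2|\nabla f|^2\le8|\nabla u|^2+R_gu^2.\qedhere \]
\end{proof}

Given $a>0$, let $G$ be the harmonic function on $M$ that is constant on $S$, satisfies the Neumann condition on $\partial M\setminus S$, and is asymptotic to $a/r$ at infinity. It is positive, and its flux through each level set is $4\pi a$. Put $\psi=1+G$. In Appendix \ref{app} we show that
\begin{equation}
\label{eq:green}
\int_M\psi^{-4}|\nabla G|^3\le\frac{4\pi}3\qquad\text{and}\qquad\int_M\psi^{-2}\frac{|\nabla^2G|^2}{|\nabla G|}\le24\pi,
\end{equation}
where the second integral is taken over $\{\nabla G\ne0\}$.

\begin{proof}[Proof of Theorem \ref{thm:conf}]
Let $a=Nm$, where $N\ge1$ is a universal constant to be chosen. Until it is chosen, the constants $C$ and $c$ do not depend on it. Consider
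\[ \hat g=\psi^4g. \]
Quantities with a hat refer to $\hat g$, and all others refer to $g$. The mass of $\hat g$ is $m+2a\le3a$, and $\hat R=\psi^{-4}R_g\ge3|df|^2_{\hat g}$. In this metric $S$ has negative mean curvature and the other boundary components are minimal. So $(M,\hat g)$ contains an exterior region. Since $M\subset\RR^3$, a single boundary component of this region encloses $S$. Apply Theorem \ref{thm:cmc} to that component. We obtain a sphere $\Sigma$ enclosing $S$ with
\[ \area(\Sigma,\hat g)\le Ca^2. \]
By \eqref{eq:V}, the metric $\gamma=\hat g|_\Sigma$ satisfies the hypothesis of the reciprocity lemma with $\lambda=c/a^2$. We claim that, for a suitable $N$,
\begin{equation}
\label{eq:good}
\area(\Sigma\cap\{f<1\},\hat g)\ge ca^2.
\end{equation}
To prove this we follow the flux of $G$ through $\Sigma$.

First we show that the flux cannot concentrate on a set of small area. Let $\Omega$ be the set bounded by the outer minimizing surface in Theorem \ref{thm:cmc}(iv), and let $\Phi\ge0$ be a smooth function that tends to zero at infinity. Comparing $\Omega$ with $\Omega\cup\{\Phi>s\}$ gives, for almost every $s>0$,
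\[ \area(\Sigma\cap\{\Phi>s\},\hat g)\le\area(\{\Phi=s\}\setminus\Omega,\hat g). \]
Integrating in $s$ and using the coarea formula, we get
\[ \int_\Sigma\Phi\,\psi^4\,dA\le\int_M|\nabla\Phi|\,\psi^4\,dV. \]
Take $\Phi=\psi^{-7}|\nabla G|^2$. Then
\begin{align*}
|\nabla\Phi|\,\psi^4&\le7\psi^{-4}|\nabla G|^3+2\psi^{-3}|\nabla G||\nabla^2G|\\
&\le8\psi^{-4}|\nabla G|^3+\psi^{-2}|\nabla^2G|^2/|\nabla G|,
\end{align*}
so \eqref{eq:green} gives $\int_\Sigma\psi^{-3}|\nabla G|^2\,dA\le C$. Since $d\hat A=\psi^4dA$, the Cauchy--Schwarz inequality yields
\begin{equation}
\label{eq:flux}
\int_Z|\nabla G|\,dA\le C\Big(\int_Z\psi^{-1}\,d\hat A\Big)^{1/2}\qquad\text{for measurable }Z\subset\Sigma.
\end{equation}

Next we use the capacity lemma. Fix $T>1$, and let $\eta=\eta(\psi)$ be a smooth non-increasing function of $\psi$ that equals $1$ for $\psi\le T$ and $0$ for $\psi\ge2T$. Let $\nu$ be the outward normal of $\Sigma$, and let $M_\Sigma$ be the part of $M$ outside $\Sigma$. The function $G$ satisfies the Neumann condition on $\partial M_\Sigma\setminus\Sigma$, and $\xi$ tends to zero at infinity. Hence
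\begin{align}
-\int_\Sigma\xi\eta\,\partial_\nu G\,dA&=\int_{M_\Sigma}\eta\langle\nabla\xi,\nabla G\rangle+\xi\eta'|\nabla G|^2\notag\\
&\le\Big(\int_M|\nabla\xi|^2\Big)^{1/2}\Big(\int_{\{\psi\le2T\}}|\nabla G|^2\Big)^{1/2}\le C\sqrt{Tma}.\label{eq:bad}
\end{align}
In the last step we used the coarea formula and the value $4\pi a$ of the flux through the level sets.

The total flux is $-\int_\Sigma\partial_\nu G\,dA=4\pi a$. The function $1-\xi\eta$ takes values in $[0,1]$ and vanishes outside $\{\psi>T\}\cup\{f<1\}$. So \eqref{eq:flux} and \eqref{eq:bad} give
\[ 4\pi a\le C\sqrt{T/N}\,a+CT^{-1/2}a+C\area(\Sigma\cap\{f<1\},\hat g)^{1/2}. \]
Choose $T$, and then $N$, so that each of the first two terms is at most $\pi a$. This proves \eqref{eq:good}.

In the notation of the reciprocity lemma, \eqref{eq:good} gives $A_-\ge ca^2$. That lemma then gives, in turn, $D_-\ge ca$, $D_+\le Ca$ and $A_+\le Ca^2$. Since $e^{2f}g\le e^{2f}\hat g$ and $a=Nm$, the theorem follows.
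\end{proof}

\section{The hoop inequality without time symmetry}
\label{sec:hoop}

We now reduce the general case to Theorem \ref{thm:conf}, following the Schoen--Yau proof of the positive energy theorem. We need the following results on Jang's equation.

\begin{fact}
Let $(M,g,k)$ have energy $E$, with $\theta_+<0$ on $\partial M$. Then $\partial M$ is enclosed by an outermost marginally outer trapped surface \cite{AM09}. Outside that surface there is a connected open set, containing a neighborhood of infinity, on which Jang's equation has a solution that decays at infinity and blows up at the boundary \cite{SY81}, \cite{Met10}. Its graph $(\bar M,\bar g)$ in $(M\times\RR,g+dt^2)$ is complete. It has one asymptotically flat end, of mass $E$. Its other ends are finite in number, and each converges smoothly to a cylinder over a boundary component of the open set. Finally, by \cite{SY81},
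\begin{equation}
\label{eq:SY}
\int_{\bar M}2|\nabla\phi|^2+R_{\bar g}\phi^2\ge\int_{\bar M}2(\mu-|J|)\phi^2
\end{equation}
for all $\phi$ that vanish far out on the cylindrical ends and are constant far out on the flat end.
\end{fact}

\begin{lemm}[Reduction lemma]
\label{lem:reduce}
Let $(M,g,k)$ have energy $E$, obey the dominant energy condition, and have weakly outer trapped boundary. For every $\varepsilon>0$ there are a closed domain $M'$ in the interior of $M$ containing a neighborhood of infinity, a metric $g'$ on $M'$, and a smooth function $f$ on $M'$ tending to zero at infinity, such that
\begin{enumerate}[(i)]
\item $(M',g')$ is an exterior region of mass at most $E+2\varepsilon$,
\item $R_{g'}\ge3|df|_{g'}^2$, and
\item $g\le2e^{2f}g'$ on $M'$.
\end{enumerate}
\end{lemm}
\begin{proof}
We first make both inequalities in the hypothesis strict. Write $\mathcal Lz=\Delta z+|k||\nabla z|$. For a large constant $b$, the function $z_0=r^{-1}-br^{-2}$ has $\mathcal Lz_0<0$ near infinity. Since $M$ is connected, we may extend $z_0$ to a positive Morse function without local minima, constant on $\partial M$, with negative derivative there along the normal $\nu$ pointing into $M$. At each critical point the Hessian has a negative direction. After composing with diffeomorphisms supported near these points, we may assume that $\Delta z_0<0$ at each of them.

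Let $z=\Psi(z_0)$, where $\Psi'>0$, $\Psi''\le0$, and $\Psi(s)=s$ near $s=0$. Then
\[ \mathcal Lz=\Psi'\mathcal Lz_0+\Psi''|\nabla z_0|^2. \]
This is negative everywhere if $\Psi''/\Psi'$ is sufficiently negative outside a small neighborhood of $s=0$. Put $\varphi=1+\varepsilon z$ and replace $(g,k)$ by $(\varphi^4g,\varphi^2k)$. The quantities $\mu$, $|J|$ and $\theta_+$ become
\[ \varphi^{-4}\Big(\mu-\frac{4\Delta\varphi}\varphi\Big),\qquad\varphi^{-4}\Big|J+\frac{4k(\nabla\varphi,\cdot)}\varphi\Big|,\qquad\varphi^{-2}\Big(\theta_++\frac{4\partial_\nu\varphi}\varphi\Big). \]
So the new data have $\mu>|J|$, $\theta_+<0$, and energy $E+2\varepsilon$. The new metric is larger than the old one.

Let $(\bar M,\bar g)$ be the Jang graph of the new data. We identify it with its projection to $M$, so that $\bar g\ge g$. On the cylindrical ends, parametrized by $t\ge0$, we have $\mu-|J|\ge\delta$ for some $\delta>0$. For large $t_1$, modify $\bar g$ on $\{t\ge t_1\}$ so that it is exactly a product on $\{t\ge t_1+1\}$. The modification tends to zero in $C^2$ as $t_1\to\infty$. Keeping the name $\bar g$, we may therefore assume that $g\le2\bar g$ and, by \eqref{eq:SY}, that
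\begin{equation}
\label{eq:Q}
Q(\phi):=\int\tfrac52|\nabla\phi|^2+R_{\bar g}\phi^2\ge\delta\int_{\{t\ge t_1\}}\phi^2
\end{equation}
for the same class of functions $\phi$.

Now cut off the cylinders at $t=t_2$, where $t_2\gg t_1$. The new boundary is totally geodesic. We claim that $Q(\phi)\ge0$ on the truncated manifold, with no condition on $\phi$ at this boundary. Choose $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1$ vanishes near $t=t_2$ and $\chi_2$ is supported in $\{t>t_1+1\}$. If $t_2$ is large we can arrange that $\frac52(|\nabla\chi_1|^2+|\nabla\chi_2|^2)\le\delta$. We have
\[ Q(\phi)=Q(\chi_1\phi)+Q(\chi_2\phi)-\tfrac52\int(|\nabla\chi_1|^2+|\nabla\chi_2|^2)\phi^2. \]
Inequality \eqref{eq:Q} applies to $\chi_1\phi$, and also to the even reflection of $\chi_2\phi$ across $t=t_2$. The claim follows.

Consequently $\int3|\nabla\phi|^2+R_{\bar g}\phi^2\ge\frac12\int|\nabla\phi|^2$ on the truncated manifold. So there is a unique solution of
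\[ -3\Delta w+R_{\bar g}w=0 \]
with Neumann boundary condition and $w\to1$ at infinity. Testing with its negative part, and then using the maximum principle, shows that $w>0$. It has an expansion $w=1-\beta/r+o(1/r)$ with
\[ 12\pi\beta=\int3|\nabla w|^2+R_{\bar g}w^2\ge0. \]

Put $g'=w^{3/2}\bar g$ and $f=-\frac34\log w$, so that $\bar g=e^{2f}g'$. The metric $g'$ has minimal boundary and mass $E+2\varepsilon-\frac34\beta$. Its scalar curvature is
\[ R_{g'}=w^{-15/8}(-8\Delta+R_{\bar g})w^{3/8}=\tfrac{15}8|d\log w|^2_{g'}=\tfrac{10}3|df|^2_{g'}. \]
We take $M'$ to be the exterior region of $g'$.
\end{proof}

We are ready to prove the second theorem announced above.

\begin{theo}
Let $(M^3,g,k)$ have ADM energy $E$, obey the dominant energy condition, and have weakly outer trapped boundary. Suppose that every embedded sphere in $M$ separates. Then each component $S$ of $\partial M$ is enclosed by a smooth embedded sphere $\Sigma$ with $\cC(\Sigma)\le CE$ and $\area(\Sigma)\le CE^2$.
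\end{theo}
\begin{proof}
Take $M'$, $g'$ and $f$ from the reduction lemma. The components of $\partial M'$ are spheres. The component of $M\setminus M'$ that contains $S$ is adjacent to exactly one of them, since otherwise one of these spheres would not separate $M$. Call that sphere $S'$. Any sphere in $M'$ that encloses $S'$ also encloses $S$ in $M$.

Apply Theorem \ref{thm:conf} to $(M',g')$, $f$ and $S'$. Since $g\le2e^{2f}g'$, we obtain a sphere $\Sigma$ enclosing $S$ with
\[ \diam(\Sigma,g)\le C(E+2\varepsilon)\qquad\text{and}\qquad\area(\Sigma,g)\le C(E+2\varepsilon)^2. \]
Here $E+2\varepsilon>0$ for every $\varepsilon>0$, because exterior regions have positive mass. The areas of the surfaces enclosing $S$ have a positive lower bound, so in fact $E>0$. The choice $\varepsilon=E$ completes the proof.
\end{proof}

\appendix

\section{Level sets of the capacitary potential}
\label{app}

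Here we prove \eqref{eq:green}. Estimates of this kind are due to Munteanu and Wang \cite{MW23}; see also \cite{AMO24} and \cite{Mia22}. We include a proof because of our mixed boundary conditions.

\begin{lemm}
Let $(M,g)$ be an exterior region and $S$ a component of $\partial M$. Let $G$ be harmonic, equal to a constant $t_0>0$ on $S$, with Neumann condition on $\partial M\setminus S$, and tending to zero at infinity. Then for almost every $t\in(0,t_0)$,
\[ \int_{\{G=t\}}|\nabla G|^2\,dA\le4\pi t^2\qquad\text{and}\qquad\int_{\{G<t\}}\frac{|\nabla^2G|^2}{|\nabla G|}\,dV\le24\pi t. \]
\end{lemm}

\begin{rema}
By monotonicity the second bound then holds for all $t>0$. The coarea formula and Fubini's theorem bound the two integrals in \eqref{eq:green} by
\[ \int_0^\infty\frac{4\pi t^2}{(1+t)^4}\,dt=\frac{4\pi}3\qquad\text{and}\qquad\int_0^\infty\frac{48\pi t}{(1+t)^3}\,dt=24\pi. \]
\end{rema}

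\begin{proof}
By the maximum principle and the Hopf lemma, every component of $\{G>t\}$ contains $S$, and every component of $\{G<t\}$ is unbounded. So both sets are connected. Since $M$ is simply connected, each regular level set $\Sigma_t=\{G=t\}$ is connected, and $\chi(\Sigma_t)\le2$.

Let $n=\nabla G/|\nabla G|$ and $I(t)=\int_{\Sigma_t}|\nabla G|^2$. The divergence theorem, applied to the locally Lipschitz field $|\nabla G|\nabla G$, shows that $I$ is locally absolutely continuous, with
\[ I'(t)=\int_{\Sigma_t}\partial_n|\nabla G| \]
at regular values. The function $I$ is positive and tends to zero as $t\to0$. The value $t_0$ is regular by the Hopf lemma, and $I'(t_0)=0$ because $S$ is minimal.

We use Stern's inequality \cite{Ste22}, in the form with Neumann boundary given in \cite[Proposition 4.2]{BKKS22}. Since $R_g\ge0$ and $\partial M$ is minimal, it gives, for regular values $s<t$,
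\begin{equation}
\label{eq:stern}
I'(t)-I'(s)\ge\int_s^t\Big(\frac12\int_{\Sigma_\tau}\frac{|\nabla^2G|^2}{|\nabla G|^2}\,dA-2\pi\chi(\Sigma_\tau)\Big)\,d\tau.
\end{equation}
The Hessian of $G$ is trace free, so $|\nabla^2G|^2\ge\frac32(\partial_n|\nabla G|)^2$. With the Cauchy--Schwarz inequality this gives
\[ I''\ge\frac34\frac{(I')^2}I-4\pi \]
in the sense of distributions. Hence the function
\[ p=I^{-3/4}I'-4\sqrt\pi\,I^{-1/4} \]
satisfies $p'\ge\sqrt{\pi/I}\,p$. It is negative at $t_0$, and therefore almost everywhere on $(0,t_0)$. Thus $I'\le4\sqrt{\pi I}$, which gives $I\le4\pi t^2$ and $I'\le8\pi t$.

Finally, since $I>0$ and $I(0+)=0$, there are regular values $s\to0$ with $I'(s)\ge0$. Using these in \eqref{eq:stern}, we obtain
\[ \frac12\int_{\{G<t\}}\frac{|\nabla^2G|^2}{|\nabla G|}\,dV\le I'(t)+4\pi t\le12\pi t.\qedhere \]
\end{proof}

\end{document}
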